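# The homotopical dimension of strata of differentials and of GL(2,ℝ)-orbit closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a component of a projectivized stratum of holomorphic Abelian differentials or of finite-area quadratic differentials or, more generally, the normalization of a projectivized $\mathrm{GL}_2^+(\mathbb R)$-orbit closure. Add a level structure, and let $n=\dim_{\mathbb C}Y$. We prove that the homotopical dimension of $Y$ is exactly $n$, and that the inclusion of every thin part of $Y$ is $(n-1)$-connected. In particular, the area-one locus of every orbit closure other than a closed orbit has one end.

## 1. Introduction

### 1.1. The problem and previous results

A smooth affine variety of complex dimension $n$ has the homotopy type of an $n$-dimensional CW complex [AF]. It is unknown whether the projectivized strata of holomorphic differentials are affine, and determining their cohomological dimensions is an open problem [CY, Problem 6.2]. For a projectivized stratum of genus $g$ and dimension $n$, the best results I know are the following.

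* Mondello [Mo, Theorem C] proved that the Dolbeault cohomological dimension is at most $g$. Hence cohomology with coefficients in flat bundles vanishes above degree $n+g$.
* Hyperelliptic components and certain strata of low genus are affine [LM, Ch], so their cohomology vanishes above degree $n$. In general, even the existence of complete curves is undecided. Mullane [Mu] excludes them for $g\le 5$ and for some strata of genus $6$.
* Boissy [Bo1] proved that every thin part of a component of a stratum of Abelian or quadratic differentials is connected. Dozier and Grushevsky [DG] reproved one-endedness for Abelian strata, extended it to meromorphic strata, and asked about the higher homology of the boundary complex.

Cohomology in low degrees is known when there are many simple zeros [CL, To]. Strata need not be aspherical [CHQY], so the problem is not one about fundamental groups alone.

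We determine the topological cohomological dimension of all strata and all orbit closures.

### 1.2. Setting

Fix $g\ge1$, $s\ge 1$, and integers $m_1,\dots,m_s\ge0$ with sum $2g-2$. Let $\mathcal H$ be the moduli space of genus $g$ curves $X$ with distinct labelled points $\Sigma=\{q_1,\dots,q_s\}$, a differential $\omega$ with divisor $\sum m_iq_i$, and a level-$\ell$ structure, where $\ell\ge3$ is fixed. Then $\mathbb P\mathcal H=\mathcal H/\mathbb C^*$ is a smooth closed subvariety of the fine moduli space $\mathcal M_{g,s}[\ell]$. The class $[\omega]\in H^1(X,\Sigma;\mathbb C)$ gives local *period coordinates* on $\mathcal H$.

**Definition.** An *invariant variety* is a smooth connected complex variety $Y$ with a finite morphism $Y\to\mathbb P\mathcal H$ such that:

1. the morphism is a holomorphic immersion;
2. the $\mathbb C^*$-bundle $M=Y\times_{\mathbb P\mathcal H}\mathcal H$ is locally identified by period coordinates with open subsets of subspaces $V_{\mathbb C}=V\otimes\mathbb C$, where $V\subset H^1(X,\Sigma;\mathbb R)$.

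We write $n=\dim_{\mathbb C}Y$, so that $\dim_{\mathbb R}V=n+1$.

The components of $\mathbb P\mathcal H$ are examples, with $n=2g+s-2$. Orientation double covers give examples that are finite orbifold covers of the components of projectivized strata of quadratic differentials with at most simple poles. Finally, every $\mathrm{GL}_2^+(\mathbb R)$-orbit closure is locally a finite union of subspaces $V_{\mathbb C}$ [EMM] and is algebraic [Fi]. So the normalization of any irreducible component of its projectivized lift to level $\ell$ is an invariant variety.

Let $A$ be the area and $\operatorname{sys}$ the length of a shortest saddle connection, where all points of $\Sigma$ count as singularities. For $\rho>0$, the *thin part* is
$$Y_\rho=\{\operatorname{sys}<\rho\sqrt A\}\subset Y .$$

### 1.3. Results

Throughout, $Y$ is an invariant variety of dimension $n$.

**Theorem A.** *The space $Y$ is homotopy equivalent to a CW complex of dimension $n$, and some covering space of $Y$ has nonzero rational homology in degree $n$. The same holds for $M$ with $n+1$ in place of $n$.*

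Thus, for both $Y$ and $M$, the homotopical dimension and the cohomological dimension (over all local systems) equal the complex dimension. For strata, this replaces the bound $n+g$ by the exact value $n$.

**Theorem B.** *For every $\rho>0$, the pair $(Y,Y_\rho)$ is $(n-1)$-connected. For all sufficiently small $\rho$, it is not $n$-connected.*

The area-one locus $M^1\subset M$ is a circle bundle over $Y$, so the same statement holds for it. Boissy's theorem is the assertion about $\pi_0$ in the case of strata.

**Corollary C.**

1. *If $n\ge2$, every thin part is connected and $Y$ has one end. The area-one locus of every orbit closure other than a closed orbit has one end.*
2. *The map $\pi_1(Y_\rho)\to\pi_1(Y)$ is surjective if $n\ge2$ and bijective if $n\ge3$.*
3. *For every local system $\mathcal L$, we have $H^i_c(Y;\mathcal L)=0$ for $i<n$. If $\overline Y$ is any algebraic compactification with boundary $D$, then $H^i(\overline Y;\mathbb Z)\to H^i(D;\mathbb Z)$ is bijective for $i\le n-2$ and injective for $i=n-1$.*
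4. *For an $n$-dimensional component of a projectivized holomorphic stratum, the boundary complex of the multi-scale compactification [BCGGM2] has no reduced rational homology outside degree $n-1$.*
5. *If $n\ge3$, then $Y$ is diffeomorphic to a Stein manifold.*

We do not prove that $Y$ is Stein in its own complex structure. The questions about affineness, complete curves and Dolbeault dimension remain open.

Everything is deduced from the next two theorems. Put
$$u=\log(A/\operatorname{sys}^2):Y\to\mathbb R .$$
This function is continuous, and its sublevel sets are compact by the standard compactness criterion [KMS, Proposition 1].

**Theorem D.** *For every $\delta>0$ there is a smooth Morse function $F:Y\to\mathbb R$ with $|F-u|<\delta$, all of whose critical points have index at most $n$.*

**Theorem E.** *There is a continuous map from the torus $T^n$ to $Y$ such that the composite $\pi_1(T^n)\to\pi_1(Y)\to\mathrm{Mod}_{g,s}$ is injective. Its image consists of multitwists.*

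### 1.4. The idea

Boissy avoids classifying configurations of short saddle connections by working in linear coordinates. There he keeps the short periods fixed and increases the area [Bo1, proof of Lemma 4.6]. After rescaling, the surface has moved further into the thin part.

We count the directions in which this move is available, to second order. Fixing periods cuts out a subspace *defined over $\mathbb R$*. On such a subspace the area form has as many positive as negative directions, whatever the configuration. A plurisubharmonic perturbation makes half of the null directions positive. The remaining directions we need come from making the shortest saddle connections unequal in length.

The use of systoles as Morse functions goes back to work on lattices and hyperbolic surfaces; see [As, Ak], and [CCh] for a smoothing of the hyperbolic systole. Mondello [Mo] studied the complex Hessian of a variant of $u$. We use the real Hessian, and only at critical points.

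## 2. Preliminaries

We identify functions on $Y$ with $\mathbb C^*$-invariant functions on $M$, and compute in period charts $U\subset V_{\mathbb C}$. We write $D^2f_x$ for the real quadratic form $v\mapsto\frac{d^2}{dt^2}\big|_{t=0}f(x+tv)$.

For a real quadratic form $Q$, let $\operatorname{ind}_+Q$ be the largest real dimension of a subspace on which $Q$ is positive definite. At a critical point of a function $f$ on $Y$, the form $D^2f$ on $V_{\mathbb C}$ is the pullback of the Hessian on $Y$ under a linear surjection. So the two have the same $\operatorname{ind}_+$. Call the critical point *good* if $\operatorname{ind}_+D^2f\ge n$. A good nondegenerate critical point has index at most $n$.

Let $\Omega$ be the alternating form on $V$ induced by the intersection pairing. It may be degenerate. We have
$$A(a+ib)=\Omega(a,b)\qquad(a,b\in V).$$
The period $z_\gamma:V_{\mathbb C}\to\mathbb C$ of a saddle connection $\gamma$ (with either orientation) is the complexification of a real linear form on $V$. Put
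$$u_\gamma=\log A-2\log|z_\gamma|,\qquad\text{so that}\qquad u=\max_\gamma u_\gamma .$$

**Lemma 2.1.** *Every point of $M$ has a period chart $U$ and a finite set $\mathcal S$ of saddle connections persisting on $U$ such that, at every point of $U$, each saddle connection with $u_\gamma\ge u-1$ belongs to $\mathcal S$.*

*Proof.* At the given point $x$, let $\mathcal S$ consist of the saddle connections of length less than $2\operatorname{sys}(x)$. They persist nearby. Suppose that $x_j\to x$ and that $\gamma_j\notin\mathcal S$ is a saddle connection on $x_j$ of length at most $e^{1/2}\operatorname{sys}(x_j)$. A subsequence converges to a chain of saddle connections on $x$ of total length less than $2\operatorname{sys}(x)$. This chain must be a single $\gamma\in\mathcal S$. Then $\gamma_j$ is the continuation of $\gamma$ for large $j$, a contradiction. ∎

**Lemma 2.2.** *There is a smooth function $\varphi:M\to\mathbb R$ with $\varphi(cx)=\varphi(x)-2\log|c|$ for $c\in\mathbb C^*$, such that*
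$$D^2\varphi_x(v)+D^2\varphi_x(iv)>0\qquad\text{for all }v\notin\mathbb Cx .$$

*Proof.* Let $\eta$ be the tautological line bundle on $\mathbb P\mathcal H$, with fibre $\mathbb C\omega$. We recall why it is ample (compare [Ch]). Let $\pi$ be the universal curve, with sections $P_i$ and relative canonical bundle $K_\pi$. The line bundle
$$K_\pi\Big(\sum P_i\Big)\cong\pi^*\eta\otimes\mathcal O\Big(\sum(m_i+1)P_i\Big)$$
is trivial along every $P_i$ and has degree $2g-2+s$ on fibres. Therefore
$$\kappa_1:=\pi_*\Big(c_1\big(K_\pi(\textstyle\sum P_i)\big)^2\Big)=(2g-2+s)\,c_1(\eta).$$
The class $\kappa_1$ is ample on $\overline{M}_{g,s}$ [Co], and $\mathbb P\mathcal H\to\overline M_{g,s}$ is quasi-finite. Hence $\eta$ is ample.

Choose sections $\sigma_j$ of some power $\eta^{a}$, $a>0$, that embed $\mathbb P\mathcal H$ in a projective space. Write $\sigma_j=f_j(x)\,x^{\otimes a}$ for $x\in M$. Each $f_j$ is holomorphic and homogeneous of degree $-a$. Put $\varphi=\frac1a\log\sum|f_j|^2$. Its Levi form is a positive multiple of the pullback of the Fubini–Study form, so it is positive off $\mathbb Cx$. ∎

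Fix such a $\varphi$ and put
$$\tau=\log A+\varphi .$$
This is a smooth function on $Y$.

## 3. The index estimate

Let $x$ lie in a chart as in Lemma 2.1, and let $w=(w_\gamma)$ be a probability vector on $\mathcal S$. For $\varepsilon\ge0$, define a linear form and two quadratic forms on $V_{\mathbb C}$, with all derivatives taken at $x$:
$$\lambda=\sum w_\gamma\,du_\gamma,\qquad Q=\sum w_\gamma D^2u_\gamma+\varepsilon D^2\tau,\qquad N=\sum w_\gamma\,(du_\gamma-\lambda)^2 .$$
They depend continuously on $(x,w)$, and $N\ge0$.

Call $(x,w)$ an *$\varepsilon$-critical pair* if $A(x)=1$, the vector $w$ is supported on shortest saddle connections of $x$, and
$$\lambda+\varepsilon\,d\tau=0\quad\text{on }V_{\mathbb C}.$$

**Proposition 3.1.** *Let $K\subset Y$ be compact. There is $\varepsilon_0>0$ with the following property. If $0<\varepsilon<\varepsilon_0$ and $(x,w)$ is an $\varepsilon$-critical pair over $K$, then $\operatorname{ind}_+(Q+CN)\ge n$ for some $C>0$.*

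*Proof.* Suppose that the conclusion fails for $\varepsilon_j$-critical pairs $(x_j,w_j)$ over $K$, where $0<\varepsilon_j\to0$. Denote their forms by $Q_j$ and $N_j$. After passing to a subsequence, we may assume that $x_j\to x$ within one chart, and that the support $S\subset\mathcal S$ of $w_j$ does not depend on $j$. Put
$$V_0=\{v\in V: z_\gamma(v)=0\text{ for all }\gamma\in S\},\qquad k=\dim_{\mathbb R}V_0,\qquad E=V_0\otimes\mathbb C .$$
Since the forms $z_\gamma$ are real, $E$ is their common kernel in $V_{\mathbb C}$. Neither $x$ nor any $x_j$ lies in $E$.

*Step 1: the null space $L_j$ of $N_j$ contains $E$ and has real codimension at least $n-k$.*

A vector $v$ lies in $L_j$ exactly when $du_\gamma(v)$ is independent of $\gamma\in S$. Equivalently,
$$\operatorname{Re}\frac{z_\gamma(v)}{z_\gamma(x_j)}\quad\text{is independent of }\gamma\in S .$$
So $E\subset L_j$. Moreover, $v\in L_j\cap iL_j$ exactly when the complex ratios $z_\gamma(v)/z_\gamma(x_j)$ all agree. Thus $L_j\cap iL_j=\mathbb Cx_j\oplus E$, which has real codimension $2(n-k)$. The codimension of $L_j\cap iL_j$ is at most twice that of $L_j$, which proves the claim.

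*Step 2: for large $j$, the form $Q_j$ is positive definite on a real $k$-dimensional subspace of $E$.*

The periods $z_\gamma$, $\gamma\in S$, are constant in the directions of $E$, and $A(x_j)=1$. So the critical equation gives $dA_{x_j}=-\varepsilon_j\,d\tau_{x_j}$ on $E$. Consequently
$$dA_x|_E=0 \tag{1}$$
and
$$Q_j=D^2A+\varepsilon_jD^2\tau_{x_j}-\varepsilon_j^2\,(d\tau_{x_j})^2\qquad\text{on }E. \tag{2}$$
Here $D^2A(v)=2A(v)$ does not depend on the base point.

Let $R$ be the radical of $\Omega|_{V_0}$. Choose a symplectic basis $a_1,b_1,\dots,a_r,b_r$ of a complement of $R$ in $V_0$, so that $\dim R=k-2r$. Let $E_+$ be the complex span of the vectors $a_l+ib_l$. It has real dimension $2r$, and
$$A\Big(\sum c_l(a_l+ib_l)\Big)=\sum|c_l|^2 .$$
The subspace $R_{\mathbb C}$ lies in the kernel of the symmetric bilinear form associated with $D^2A|_E$.

By this and (1), the form $D^2(\log A)_x$ vanishes on $R_{\mathbb C}$. Hence $D^2\tau_x=D^2\varphi_x$ on $R_{\mathbb C}$. Since $R_{\mathbb C}\cap\mathbb Cx=0$, Lemma 2.2 shows that a real subspace of $R_{\mathbb C}$ on which $D^2\tau_x\le0$ contains no complex line. Such a subspace has at most half the real dimension of $R_{\mathbb C}$. Therefore $D^2\tau_x$ is positive definite on some real subspace $R_+\subset R_{\mathbb C}$ of dimension $k-2r$.

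Fix a norm on $V_{\mathbb C}$. There are constants $c,c'>0$ such that, for large $j$ and all $v\in E_+$ and $v'\in R_+$,
$$D^2A(v+v')\ge c|v|^2,\qquad D^2\tau_{x_j}(v+v')\ge c|v'|^2-c'|v|^2,\qquad d\tau_{x_j}(v+v')^2\le c'(|v|^2+|v'|^2).$$
In the middle inequality the cross term has been absorbed using the arithmetic–geometric mean inequality. By (2),
$$Q_j(v+v')\ge(c-c'\varepsilon_j-c'\varepsilon_j^2)\,|v|^2+\varepsilon_j(c-c'\varepsilon_j)\,|v'|^2 .$$
So for large $j$, the form $Q_j$ is positive definite on $E_+\oplus R_+$, which has real dimension $k$.

*Step 3: conclusion.*

Fix such a $j$. By Step 1 there is a real subspace $W$ of dimension $n-k$ with $W\cap L_j=0$. The space $\Pi=E_+\oplus R_+\oplus W$ has dimension $n$, and the null space of $N_j|_\Pi$ is $E_+\oplus R_+$. By Step 2, $N_j$ is strictly positive on the compact set $\{v\in\Pi:|v|=1,\ Q_j(v)\le0\}$. Hence $Q_j+CN_j$ is positive definite on $\Pi$ for large $C$. This contradicts the choice of $(x_j,w_j)$. ∎

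## 4. Proof of Theorem D

### 4.1. Smoothing the systole

Let $\theta(t)=\exp\big(4t/(1+t)\big)$ for $t>-1$, and $\theta(t)=0$ for $t\le-1$. This function is smooth, $\theta(0)=1$, and $\theta'>0$ on $(-1,\infty)$. For $-1<t\le0$,
$$\frac{\theta''(t)}{\theta'(t)}=\frac4{(1+t)^2}-\frac2{1+t}\ge 2 .$$
In particular $\theta''\ge\theta'$ on $(-\infty,0]$.

For $p\ge1$, define $h_p:Y\to\mathbb R$ by the equation
$$\sum_\gamma\theta\big(p(u_\gamma-h_p)\big)=1, \tag{3}$$
where the sum is over all saddle connections. As a function of the unknown $h_p$, the left side is continuous, and is strictly decreasing where it is positive. It is at least $1$ at $u$ and vanishes at $u+1/p$. So there is a unique solution, and
$$u\le h_p<u+1/p .$$
Only saddle connections with $u_\gamma>u-1/p$ contribute to (3). By Lemma 2.1 we may sum locally over a fixed finite set $\mathcal S$. The implicit function theorem then shows that $h_p$ is smooth.

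Write $\theta'_\gamma$ and $\theta''_\gamma$ for the derivatives of $\theta$ at $p(u_\gamma-h_p)\le0$. Put $w_\gamma=\theta'_\gamma/\sum_\beta\theta'_\beta$. Differentiating (3) once and twice gives
$$dh_p=\sum w_\gamma\,du_\gamma,\qquad D^2h_p=\sum w_\gamma D^2u_\gamma+p\sum_\gamma\frac{\theta''_\gamma}{\sum_\beta\theta'_\beta}\,(du_\gamma-dh_p)^2 .$$
Define $F_{p,\varepsilon}=h_p+\varepsilon\tau$. With these weights $w$ and the notation of Section 3,
$$dF_{p,\varepsilon}=\lambda+\varepsilon\,d\tau,\qquad D^2F_{p,\varepsilon}\ge Q+pN. \tag{4}$$

Since $w_\gamma>0$ implies $u_\gamma>u-1/p$, we also have:

$(*)$ If $x_j\to x$ and $p_j\to\infty$, then every limit of the weight vectors of $h_{p_j}$ at $x_j$ is supported on shortest saddle connections of $x$.

**Lemma 4.1.** *Let $K\subset Y$ be compact and $0<\varepsilon<\varepsilon_0(K)$. For all sufficiently large $p$, every critical point of $F_{p,\varepsilon}$ in $K$ is good.*

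*Proof.* Otherwise there are $p_j\to\infty$ and critical points $x_j\in M^1$ of $F_{p_j,\varepsilon}$ over $K$ that are not good. Pass to a subsequence along which the points and their weight vectors converge to $(x,w)$. By (4) and $(*)$, this is an $\varepsilon$-critical pair.

By Proposition 3.1, some $Q+CN$ at $(x,w)$ is positive definite on an $n$-dimensional subspace $\Pi$. By continuity, so is the corresponding form $Q_j+CN_j$ at $x_j$ for large $j$. Once $p_j\ge C$, inequality (4) shows that $x_j$ is good, a contradiction. ∎

### 4.2. Regular values of $u$

Call $c\in\mathbb R$ a *critical value of $u$* if $c=u(x)$ for some $0$-critical pair $(x,w)$.

**Lemma 4.2.** *The critical values of $u$ form a closed set of measure zero.*

*Proof.* By Lemma 2.1, a limit of $0$-critical pairs is $0$-critical. Since $u$ is proper on $M^1$, the set of critical values is closed.

For a chart $U$ and a nonempty subset $S\subset\mathcal S$, consider the smooth function $(x,w)\mapsto\sum_{\gamma\in S} w_\gamma u_\gamma(x)$ on the product of $U$ with the open simplex on $S$. A $0$-critical pair with support $S$ is a critical point of this function, with value $u(x)$. Indeed, the derivative in $x$ is $\lambda=0$, and the derivative in $w$ vanishes because all $u_\gamma(x)$, $\gamma\in S$, are equal. Countably many charts cover $M$, so Sard's theorem finishes the proof. ∎

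### 4.3. Gluing

Choose disjoint nondegenerate compact intervals $I_1<I_2<\cdots$ that tend to infinity and contain no critical value of $u$. Choose smooth functions $\chi_j:Y\to[0,1]$ equal to $0$ near $\{u\le\min I_j\}$ and to $1$ near $\{u\ge\max I_j\}$.

*Claim.* For each $j$ there is $\delta_j>0$ with the following property. If $F'=F_{p',\varepsilon'}$ and $F''=F_{p'',\varepsilon''}$, where $1/p',1/p'',\varepsilon',\varepsilon''$ all lie in $(0,\delta_j)$, then $(1-\chi_j)F'+\chi_jF''$ has no critical point in $u^{-1}(I_j)$.

To see this, note that the differential of this function is
$$(1-\chi_j)\,dF'+\chi_j\,dF''+(F''-F')\,d\chi_j .$$
Suppose it vanishes along a sequence of points of the compact set $u^{-1}(I_j)$, with all four parameters tending to $0$. The last term tends to $0$, as do the terms involving $d\tau$. By (4) and $(*)$, a subsequence yields a $0$-critical pair over $u^{-1}(I_j)$, whose weight vector is a convex combination of the two limiting weight vectors. This contradicts the choice of $I_j$ and proves the claim.

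Put $K_j=\{u\le\max I_j\}$ and $\delta_0=1$. Using Lemma 4.1, choose first $\varepsilon_j$ and then $p_j$ so that $F_j=F_{p_j,\varepsilon_j}$ satisfies:

* $\varepsilon_j$ and $1/p_j$ are less than $\min(\delta_{j-1},\delta_j)$;
* $|F_j-u|<\delta/2$ on $K_j$;
* all critical points of $F_j$ in $K_j$ are good.

Define $\widetilde F$ to be $F_1$ where $u\le\min I_1$, to be $(1-\chi_j)F_j+\chi_jF_{j+1}$ where $u\in I_j$, and to be $F_{j+1}$ where $u$ lies between $I_j$ and $I_{j+1}$. Then $\widetilde F$ is smooth, $|\widetilde F-u|<\delta/2$, and all its critical points are good.

The $2$-jets with zero differential and $\operatorname{ind}_+<n$ form a closed subset of the jet bundle. So having only good critical points is an open condition in the strong Whitney $C^2$ topology. Morse functions are dense in that topology. A Morse function $F$ sufficiently close to $\widetilde F$ proves Theorem D. ∎

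## 5. Proof of Theorem E

We show that the most degenerate stable curves in the closure of $Y$ are isolated, and then find the torus near one of them.

### 5.1. A lemma on meromorphic differentials

Let $C$ be a smooth stable $r$-pointed curve of genus $h$. Let $\omega\ne0$ be a meromorphic differential on $C$ whose zeros and poles are all marked. Let $P$ be the set of poles and $\Sigma_0$ the set of other marked points. Then $\Sigma_0\neq\emptyset$, since otherwise $2h-2\le-r$, contradicting stability.

We use the following standard facts (see [Bo2, BCGGM2]). The flat metric on $C\setminus P$ is complete. The periods of $\omega$ on $H_1(C\setminus P,\Sigma_0)$ are local coordinates on its stratum. The group $\mathrm{GL}_2^+(\mathbb R)$ acts on the stratum. The projectivized stratum is a closed subvariety of $\mathcal M_{h,r}$.

Call $\omega$ *collinear* if all its periods lie on one real line through $0$. This is a closed condition on the projectivized stratum.

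**Lemma 5.1.** *If the $\mathrm{GL}_2^+(\mathbb R)$-orbit of $(C,\omega)$ has relatively compact image in $\mathcal M_{h,r}$, then $\omega$ is collinear.*

*Proof.* Locally on the stratum, $\operatorname{sys}$ is bounded below, and $H_1(C\setminus P,\Sigma_0)$ is spanned by paths of bounded length with endpoints in $\Sigma_0$. By completeness, these paths tighten to chains of saddle connections. The orbit is relatively compact in the projectivized stratum. So there is a constant $c$ such that, on every surface of the orbit, the homology group is spanned by saddle connections of length at most $c\cdot\operatorname{sys}$.

Rotate $\omega$ so that some saddle connection, of length $l$, is vertical. For $t\ge1$, the surface $\operatorname{diag}(t,1)\cdot(C,\omega)$ has systole at most $l$. Hence the homology group is spanned by saddle connections of $(C,\omega)$ that have length at most $cl$ and horizontal component at most $cl/t$. There are only finitely many saddle connections of length at most $cl$. Taking $t$ large, we see that vertical saddle connections span. ∎

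### 5.2. The deepest boundary locus is finite

There is a projective variety $Z_1$ with a finite surjective morphism to the stack $\overline{\mathcal M}_{g,s}$ [ACG, Chapter XII]. Let $Z^\circ$ be the normalization of a component of $Y\times_{\overline{\mathcal M}_{g,s}}Z_1$ that dominates $Y$. Let $Z$ be the normalization of $Z_1$ in the function field of $Z^\circ$.

Then $Z$ is an irreducible projective variety of dimension $n$. It carries a family of stable pointed curves whose moduli map is finite. Since $Y\to\mathcal M_{g,s}$ is finite, the locus of smooth fibres is exactly $Z^\circ$, and there the family is pulled back from $Y$. The image of $Z$ in $\overline M_{g,s}$ is the closure of the image of $Y$.

Let $\nu$ be the largest number of nodes of a fibre, and let $B\subset Z$ be the closed subvariety where the fibre has $\nu$ nodes. By a *piece* of a stable curve we mean a component of its normalization, pointed by the marked points and the preimages of the nodes. The set $B$ is compact and the number of nodes is constant on it. So the pieces of the fibres over $B$ range over compact subsets of finitely many spaces $\mathcal M_{h,r}$.

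**Proposition 5.2.** *The set $B$ is finite.*

*Proof.* We first note that the image of $M$ in $\mathcal H$ is $\mathrm{GL}_2^+(\mathbb R)$-invariant. It is closed, and each of its points stays in it under a neighbourhood of the identity, because the action preserves $V_{\mathbb C}=V\otimes\mathbb R^2$. Invariance follows because the group is connected.

*Step 1: limit differentials.* Let $b\in B$. Choose a holomorphic arc $t\mapsto b(t)$ with $b(0)=b$ and $b(t)\in Z^\circ$ for $t\ne0$. Let $X_t$ be the fibres of the family $\pi$ over this arc. A generator of the rank-one sheaf $\pi_*K_\pi(-\sum m_iP_i)$ gives differentials $\omega_t$ on $X_t$ with divisor $\sum m_iq_i$ for $t\neq0$.

For each piece $C$ of $X_0$, let $a_C$ be the order of vanishing of this generator along $C$. Then $t^{-a_C}\omega_t$ converges, away from the special points of $C$, to a nonzero meromorphic differential $\omega_C$. Its zeros and poles are all special points. This is the usual twisted differential of a one-parameter family [BCGGM1].

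*Step 2: each $\omega_C$ is collinear.* Fix $G\in\mathrm{GL}_2^+(\mathbb R)$ and let $t\to0$ through positive reals. We claim that the pointed curve underlying $G\cdot(X_t,\omega_t)$ converges to the stable curve that has the same dual graph as $X_0$ and has pieces $G\cdot(C,\omega_C)$. (Compare [MW].)

Let $X'\subset X_0$ be the complement of arbitrarily small disc neighbourhoods of the special points. A smooth trivialization of the family near $X'$ gives embeddings $e_t:X'\to X_t$. Their complements consist of one annulus for each node and one disc for each marked point. On $X'\cap C$, the derivative of $e_t$ in the flat coordinates of $\omega_C$ and $\omega_t$ is $t^{a_C}(I+o(1))$, uniformly.

Applying $G$ to both flat structures conjugates this derivative by $G$. Since $t^{a_C}$ is a real scalar, the derivative is still $t^{a_C}(I+o(1))$. So the dilatation of $e_t$ for the new conformal structures tends to $1$. By the quasiconformal description of the topology of $\overline{\mathcal M}_{g,s}$ (see [BCGGM2, §3]), this proves the claim.

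By invariance, the limit curve lies in the closure of the image of $Y$. It has $\nu$ nodes, so it is a fibre over $B$. Hence the pointed curve underlying $G\cdot(C,\omega_C)$ lies in a compact set independent of $G$. By Lemma 5.1, $\omega_C$ is collinear.

*Step 3: finiteness.* Suppose that $\dim B>0$. Then there is a holomorphic disc in $B$ on which the moduli map is nonconstant. Over this disc the pieces form families of smooth pointed curves, and one of these has a nonconstant moduli map $\psi$ to some $\mathcal M_{h,r}$.

By Step 2, the image of $\psi$ lies in the union of the collinear loci of countably many projectivized strata. These loci are closed. By Baire's theorem, a smaller disc maps into a single one. On that disc, the ratios of the periods to a fixed nonzero period are holomorphic and real, hence constant. These ratios are local coordinates on the projectivized stratum, so $\psi$ is constant. This is a contradiction. ∎

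### 5.3. The torus

Fix $b\in B$. Let $f_1,\dots,f_\nu$ be the smoothing parameters of the nodes, pulled back from the Kuranishi space to a neighbourhood of $b$ in $Z$. Near $b$ we have $Z^\circ=\{f_1\cdots f_\nu\ne0\}$. By Proposition 5.2, we may assume that $b$ is the only common zero of the $f_j$.

Consider a loop in $Z^\circ$ near $b$ along which $f_j$ has winding number $k_j$. Its monodromy is the product of the $k_j$-th powers of the Dehn twists about the vanishing cycles. By stability, these twists generate a subgroup $\mathbb Z^\nu\subset\mathrm{Mod}_{g,s}$.

Take a resolution $\sigma:\widetilde Z\to Z$ such that the preimage of $Z\setminus Z^\circ$ is a normal crossing divisor. Each point of $\sigma^{-1}(b)$ is the centre of a coordinate polydisc on which
$$f_j\circ\sigma=(\text{unit})\cdot\zeta_1^{e_{j1}}\cdots\zeta_n^{e_{jn}}\qquad(1\le j\le\nu).$$
We shrink the polydiscs so that the units and their inverses are bounded.

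Suppose that the matrix $(e_{ja})$ has rank $n$ for one of these polydiscs. Then a small torus $\{|\zeta_1|=\dots=|\zeta_n|=\text{const}\}$ maps to $Z^\circ$, and hence to $Y$. Its monodromy $\mathbb Z^n\to\mathbb Z^\nu$ is given by this matrix, so it is injective. This is the torus required by Theorem E.

It remains to rule out that all these matrices have rank less than $n$. This is a local form of the dimension theorem for tropicalizations [BG], and we give a direct argument.

Assume that all the ranks are less than $n$. Choose a compact neighbourhood $O$ of $b$, contained in an affine open set, whose preimage is covered by finitely many of the polydiscs. For each of these polydiscs and each $n$-element subset $J\subset\{1,\dots,\nu\}$, the rows indexed by $J$ are linearly dependent. So there is a nonzero vector $c\in\mathbb Z^\nu$, supported on $J$, such that $\sum_{j\in J} c_j\log|f_j\circ\sigma|$ is bounded on the polydisc wherever it is defined.

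Choose $\beta\in\mathbb R_{>0}^\nu$ orthogonal to none of these finitely many vectors $c$, and put $r_j=e^{-t\beta_j}$. For sufficiently large $t$:

* no point of $O$ satisfies $n$ of the equations $|f_j|=r_j$;
* the nonempty compact set $\Delta=\{z\in O:|f_j(z)|\le r_j\text{ for all }j\}$ lies in the interior of $O$.

Choose $z_0\in\Delta$ for which $J=\{j:|f_j(z_0)|=r_j\}$ is as large as possible. Then $|J|<n$. Consider the compact set
$$\Delta'=\{z\in\Delta: f_j(z)=f_j(z_0)\text{ for all }j\in J\}.$$
By maximality of $J$, we have $|f_j|<r_j$ on $\Delta'$ for every $j\notin J$. So $\Delta'$ is an analytic subset of the open set $\{z\in\operatorname{int}O:|f_j(z)|<r_j\text{ for }j\notin J\}$. It is nonempty and is cut out by fewer than $n$ equations, so it has positive dimension. But an affine variety contains no compact analytic set of positive dimension. This contradiction proves Theorem E. ∎

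## 6. Proofs of Theorems A and B and Corollary C

**Proof of Theorem A.** The function $F$ of Theorem D has compact sublevel sets. By Morse theory, $Y$ is homotopy equivalent to a CW complex of dimension at most $n$. The space $M$ retracts onto a circle bundle over $Y$, so it is homotopy equivalent to a complex of dimension at most $n+1$.

Let $Y'\to Y$ be the covering associated with the subgroup $\pi_1(T^n)\cong\mathbb Z^n$ given by Theorem E. The torus lifts to $Y'$, and the classifying map $Y'\to K(\mathbb Z^n,1)=T^n$ is a left homotopy inverse of this lift. Hence $H_n(Y';\mathbb Q)\ne0$.

Let $M'$ be the pullback of $M$ to $Y'$. Since $Y'$ has no homology above degree $n$, the Gysin sequence gives $H_{n+1}(M';\mathbb Q)\cong H_n(Y';\mathbb Q)\neq0$. ∎

**Proof of Theorem B.** We have $Y_\rho=\{u>c\}$ with $c=-2\log\rho$. Let $f:(D^k,\partial D^k)\to(Y,Y_\rho)$ be continuous, with $0\le k\le n-1$. Choose $\delta>0$ with $u>c+3\delta$ on $f(\partial D^k)$, and take $F$ from Theorem D. Choose regular values $a<b$ of $F$ with $c+\delta<a<c+2\delta$ and $b>\max F\circ f$. Then
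$$f(\partial D^k)\subset\{a\le F\le b\}\subset Y_\rho .$$
Every critical point of $-F$ has index at least $n$. So, up to homotopy, $\{F\le b\}$ is obtained from $\{a\le F\le b\}$ by attaching cells of dimension at least $n$. Therefore $f$ is homotopic, relative to its boundary, to a map into $Y_\rho$. This proves that the pair is $(n-1)$-connected.

For the second statement, Theorem A gives a local system $\mathcal L$ with $H_n(Y;\mathcal L)\ne0$. By Poincaré duality,
$$\varinjlim_{\rho\to0}H^n(Y,Y_\rho;\mathcal L)=H^n_c(Y;\mathcal L)\cong H_n(Y;\mathcal L)\ne0 .$$
So $H^n(Y,Y_\rho;\mathcal L)\ne0$ for all small $\rho$, and the pair is not $n$-connected. ∎

**Proof of Corollary C.**

(1) and (2) follow from Theorem B and the homotopy sequence of the pair, since the complements of the $Y_\rho$ form a compact exhaustion of $Y$. An orbit closure other than a closed orbit has complex dimension at least $3$, so $n\geq2$. The thin parts of its area-one locus are continuous images of those of $M^1$, so they are nonempty and connected.

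(3) By Poincaré duality and Theorem A, $H^i_c(Y;\mathcal L)\cong H_{2n-i}(Y;\mathcal L)=0$ for $i<n$. Now use $H^i(\overline Y,D;\mathbb Z)=H^i_c(Y;\mathbb Z)$.

(4) The coarse space of the component is the quotient of an invariant variety by a finite group. So its rational cohomology vanishes above degree $n$. The multi-scale compactification is a smooth proper Deligne–Mumford stack with normal crossing boundary [BCGGM2]. For such a compactification, the reduced rational homology of the boundary complex in degree $i-1$ is isomorphic to $\mathrm{Gr}^W_{2n}H^{2n-i}$ of the interior [CGP, Theorem 5.8]. This vanishes for $i<n$, and the boundary complex has dimension at most $n-1$.

(5) Eliashberg [El] proved that an almost complex manifold of real dimension $2n>4$ admits a Stein structure if it has an exhausting Morse function with all indices at most $n$. Theorem D provides such a function. ∎

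**Remark.** As a check on the numbers, Theorem A recovers the rational form of Harer's sharp bound [Ha]. For $g\ge2$, the projectivized Hodge bundle over $\mathcal M_g[\ell]$ is a finite union of strata, each of dimension at least $2g-1$. By Corollary C(3) and transfer, its compactly supported cohomology with coefficients in any rational local system vanishes below degree $2g-1$. By Leray–Hirsch, the same holds for $\mathcal M_g[\ell]$. So the homology of $\mathcal M_g[\ell]$ with such coefficients vanishes above degree $(6g-6)-(2g-1)=4g-5$.
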